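\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SB}{\mathrm{SB}}
\DeclareMathOperator{\ini}{in}

\title[Irrational forms and cyclic quotients of affine space]{Forms and cyclic quotients of affine space which are not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct forms of affine space which are not stably rational, over every non-archimedean real closed field and over $\C(s)$. For every $m\geq 2$ we obtain a polynomial automorphism of order $m$ of a complex affine space whose field of invariants is not stably rational.
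\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties with large automorphism groups can have many real forms. Projective examples with infinitely many were found by Lesieutre~\cite{Les} and, among rational surfaces, by Dinh, Oguiso and Yu~\cite{DOY}. Dubouloz, Freudenburg and Moser-Jauslin~\cite{DFM} gave rational affine examples, and Bot~\cite{Bot} found a rational affine surface with uncountably many. The basic case is affine space itself. Kambayashi~\cite{Kam} proved that separable forms of the plane are trivial, and the question in dimension at least three is recorded as open in~\cite{Sah}; see~\cite{Kra} for the surrounding problems.

The equivariant counterpart is the linearisation problem for polynomial automorphisms of finite order. A fourfold $X\not\cong\A^4_\C$ with $X\times\A^1\cong\A^5_\C$ was recently constructed in~\cite{OAI} and generalised in~\cite{ADWW}. Multiplying the last factor by a nontrivial root of unity gives a nonlinearisable automorphism, but its quotient is again an affine space. One may therefore hope that both problems keep a positive answer in birational geometry. Is a form of affine space always rational, and is the quotient of affine space by a cyclic group? We show that neither need even be stably rational.

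\begin{theorem}\label{main}
~
\begin{enumerate}[\rm(i),leftmargin=*]
\item Over every non-archimedean real closed field $R$ there is a variety $X$ with $X_{R(\sqrt{-1})}\cong\A^{20}$ which is not stably rational over $R$.
\item For every prime $\ell$ there is a form of an affine space over $\C(s)$, split by $\C(s^{1/\ell})$, whose function field is not stably rational over $\C(s)$, or even over $\C$.
\item For every $m\geq2$ there are $n\geq 1$ and a $\C$-automorphism $\varphi$ of order $m$ of $\C[x_1,\dots,x_n]$ such that $\C(x_1,\dots,x_n)^\varphi$ is not stably rational over $\C$.
\end{enumerate}
\end{theorem}

By Fischer's theorem~\cite{Fis}, a linear action of a finite abelian group has a rational field of invariants; Saltman's counterexamples~\cite{Sal} to Noether's problem over $\C$ use nonabelian groups. So the automorphism in (iii) is not conjugate to a linear map in the Cremona group, however many variables one adds.

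The forms in (i) have a simple birational description. If $\tau\in R$ is a positive infinitesimal, then $X$ is stably birational to the variety
\begin{align*}
z_1^2+z_2^2+z_3^2+z_4^2&=(b+1)(b+2)(b+3)-6a,\\
w_1^2+w_2^2+w_3^2+w_4^2&=(c+1)(c+2)(c+3)-6a,\\
\tau^4(b+2c)&=a^2(1-a).
\end{align*}
The last equation defines an affine plane. The right-hand sides of the first two define two curves in it, both isomorphic to $\A^1$, with a single real point in common. This alone produces the form of affine space. Its irrationality is detected by the specialisation map of Nicaise and Shinder~\cite{NS} and Kontsevich and Tschinkel~\cite{KT}, which we compute by toric methods in the manner of Nicaise and Ottem~\cite{NO}.

Other geometrically rational varieties with connected real locus were shown to be irrational over non-archimedean real closed fields by Benoist and Pirutka~\cite{BP}, and not stably rational by Colliot-Th\'el\`ene, Pirutka and Scavia~\cite{CPS}. The complex variety of Gong, Liang and Xu~\cite{GLX} which is retract rational but not stably rational is built, like ours in (iii), as the total space of a geometrically rational variety over a function field.

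Our argument does not reach the field $\R$. For small real $\tau>0$ the equations above still give real forms of $\A^{20}$, but we do not know whether any of them fails to be stably rational.

\begin{question}
Is every form of affine space over $\R$ stably rational?
\end{question}

Section~\ref{prelim} collects the results we quote. In Section~\ref{forms} we construct the forms, and in Section~\ref{special} we compute their specialisation. Section~\ref{real} proves (i), and Section~\ref{cyclic} proves (ii) and (iii).

\section{Preliminaries}\label{prelim}

\subsection{Rationality and division algebras}
All fields have characteristic zero. A \emph{form of $\A^n$ over $K$, split by $L$}, is a $K$-variety $X$ with $X_L\cong\A^n_L$. Two irreducible varieties are \emph{stably birational} if they become birational after multiplication by affine spaces, and a variety is \emph{stably rational} if it is stably birational to a point. It is \emph{retract rational} if the identity of some dense open subset factors through an open subset of an affine space. This is a stable birational invariant. If $X$ is retract rational over $k$, every unramified class in $H^3(k(X),\mu_\ell^{\otimes2})$ comes from $k$; see~\cite{Mer}.

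Let $A$ be a central division algebra of prime degree $\ell$ over $k$. We write $N$ for its reduced norm and $z^\#$ for the adjugate, so that $zz^\#=N(z)$. Over an extension of $k$, either $A$ splits or $N$ remains anisotropic. The second case holds over the function field of a variety with a smooth $k$-point, by the Lang--Nishimura lemma applied to the Severi--Brauer variety.

We put $G=\{z\in A: N(z)=1\}$. By Wang's theorem~\cite{Wan}, the generic point of $G$ is a product of commutators of units of $A\otimes k(G)$. Hence some commutator map $(A^\times)^{2r}\to G$ has a rational section, and $G$ is retract rational.

\subsection{Specialisation}
Let $\Z[\SB_k]$ be the free abelian group on the stable birational classes of irreducible $k$-varieties. The class of a smooth variety is the sum of the classes of its components, and $1$ is the class of a point. A \emph{stratum} $\Delta$ of a divisor with simple normal crossings is an irreducible component of an intersection of some of its components. We write $c(\Delta)$ for its codimension in the divisor.

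\begin{theorem}[{\cite[Section~3]{KT}, \cite[Sections~3.2 and~4.1]{NS}}]\label{spec}
Let $X$ be an irreducible variety over $k(\!(t)\!)$. Let $\mathcal X$ be a regular flat proper $k[\![t]\!]$-scheme with generic fibre birational to $X$, whose special fibre has simple normal crossings, possibly with multiplicities. The sum over its strata
\[
\rho(X)=\sum_\Delta(-1)^{c(\Delta)}[\Delta]\in\Z[\SB_k]
\]
depends only on the stable birational class of $X$. In particular $\rho(X)=1$ if $X$ is stably rational. If the special fibre is reduced, then $\rho(X)=1$ as soon as $X$ is stably rational over $\bigcup_n k(\!(t^{1/n})\!)$.
\end{theorem}

\section{The forms}\label{forms}

\subsection{Forms attached to two lines}
A function on $\A^2$ is a \emph{coordinate} if it is a component of an automorphism.

\begin{proposition}\label{criterion}
Let $A$ be a central simple algebra of degree $\ell$ over a field $K$, split by $L$. Let $f_1,f_2$ be coordinates on $\A^2_K$. Suppose that the curves $f_1=0$ and $f_2=0$ meet transversally at a $K$-point $P$, and that the residue field of every other common point splits $A$. Then
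\[
B=\{(x,z,w)\in\A^2\times A\times A : N(z)=f_1(x),\ N(w)=f_2(x)\}
\]
is stably birational to a form $X$ of $\A^{4\ell^2+2\ell}$ which is split by $L$ and has a $K$-point.
\end{proposition}

The second step below is a variant of a change of variables of Asanuma~\cite{Asa}. The third goes back to the quasi-affine quotients of affine space of Winkelmann~\cite{Win} and of Asok and Doran~\cite{AD}.

\begin{proof}
\emph{Step 1: an open subset of $B$.} Choose a coordinate system $(\xi,f_2)$ with $\xi(P)=0$. On the line $f_2=0$ we have $f_1=\xi h(\xi)$ with $h(0)\neq0$. Let $Z$ be the reduced zero scheme of $h$ on this line. By hypothesis there is $\varepsilon\in A\otimes\mathcal O(Z)$ of rank one at every point. The left ideal it generates is free of rank $\ell$ over $\mathcal O(Z)$. Write $z^\#\varepsilon$ and $w^\#\varepsilon$ in a basis and lift the coefficients to $K[\xi]$. This gives functions $\phi_1,\dots,\phi_{2\ell}$ on $B$. Put $\phi_0=h(\xi)$, and let $U\subset B$ be the complement of the common zero set of the $\phi_i$. On that set $N(w)=0$, so it lies over $Z$ and has dimension less than $2\ell^2$. Hence $U$ is dense in $B$.

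Extend scalars to $L$, so that $z$ and $w$ are matrices. As $\mathcal O(Z_L)$ is a product of fields, some product of elementary matrices moves the image of $\varepsilon$ to the last coordinate axis. Lift it to $\mathrm{SL}_\ell(L[\xi])$ and multiply $z$ and $w$ on the left by the lift. Let $v,v'$ be the last rows of the new $z,w$, and let $M=\A^{2\ell(\ell-1)}$ be the space of their other rows. Expansion along the last row gives $N(z)=u\cdot v$ and $N(w)=u'\cdot v'$, where the cofactor vectors $u,u'$ are functions on $M$. They are the last columns of $z^\#$ and $w^\#$. Therefore
\[
U_L=\{u\cdot v=f_1,\ u'\cdot v'=f_2\}\smallsetminus\{u=u'=0,\ h(\xi)=0\}.
\]

\emph{Step 2: straightening the second line.} Choose a coordinate system $(x_1,f_1)$, and write $x_1=\psi(\xi)$ on the line $f_2=0$. With a new variable $\zeta$, the column vectors
\[
\alpha=(f_1-\zeta h(\zeta),\ x_1-\psi(\zeta)),\qquad \beta=(f_2,\ \zeta-\xi)
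\]
generate the same ideal $I$ on $\A^2\times\A^1$, that of a curve isomorphic to $\A^1$. Write $\beta=\Lambda\alpha$. Both pairs are bases of $I/I^2$, so $\det\Lambda$ is a nonzero constant modulo $I$. For a column $\gamma$, adding the matrix $\gamma\,(-\alpha_2,\alpha_1)$ to $\Lambda$ preserves $\beta=\Lambda\alpha$ and adds $\beta_1\gamma_2-\beta_2\gamma_1$ to the determinant. So we may take $\Lambda$ invertible.

Let $\Xi$ be a $2\times\ell$ matrix of variables. The substitution $\Xi\mapsto\Lambda^{-1}\Xi$ identifies
\[
\{u\cdot v=f_1,\ \beta=\Xi u'\}\quad\text{with}\quad\{u\cdot v=f_1,\ \alpha=\Xi u'\}.
\]
Eliminating $\zeta$ on the left gives $B_L\times\A^\ell$. Eliminating $x_1$ and $f_1$ on the right gives $Q\times\A^\ell$, where $\mathbf u=(u,u')$ and
\[
Q=\{\mathbf u\cdot\mathbf v=\zeta h(\zeta)\}\subset M\times\A^{2\ell}_{\mathbf v}\times\A^1_\zeta.
\]
Since $\zeta=\xi$ wherever $u'=0$, we get $U_L\times\A^\ell\cong Q^\circ\times\A^\ell$ with $Q^\circ=Q\smallsetminus\{\mathbf u=0,\ h(\zeta)=0\}$.

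\emph{Step 3: a torsor over $Q^\circ$.} On $Q^\circ$ the vector $(\mathbf u,h(\zeta))$ vanishes nowhere and is orthogonal to $(\mathbf v,-\zeta)$. By exactness of the Koszul complex, the skew-symmetric matrices of size $2\ell+1$ sending the first vector to the second form a torsor under a vector bundle of rank $\ell(2\ell-1)$ on $Q^\circ$. Such a matrix consists of a skew-symmetric block $\Theta$ of size $2\ell$ and a column $\mathbf v_1$, and the condition reads
\[
\zeta=\mathbf u\cdot\mathbf v_1,\qquad \mathbf v=\Theta\mathbf u+h(\zeta)\mathbf v_1 .
\]
Conversely, for any point of $M$ and any $\Theta$ and $\mathbf v_1$, these formulas define a point of $Q$. It lies in $Q^\circ$, because $\mathbf u=0$ forces $\zeta=0$. So the torsor is an affine space. Multiplying by $\A^\ell$, we obtain a vector bundle torsor $\A^{4\ell^2}\to U_L\times\A^\ell$. In particular $B$ is geometrically irreducible.

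\emph{Step 4: the form.} Following Jouanolou~\cite{Jou}, let
$J=\{\sum_i\phi_iy_i=1\}\subset B\times\A^{2\ell+1}$.
It is an affine $K$-variety and a torsor under a vector bundle of rank $2\ell$ on $U$. Vector bundle torsors over affine schemes are trivial. Hence $J_L\times_{U_L}\A^{4\ell^2}$ is a vector bundle over $\A^{4\ell^2}$, and is isomorphic to $\A^{4\ell^2+2\ell}$ by the Quillen--Suslin theorem. It is also a vector bundle of rank $\ell(2\ell-1)$ over $J_L\times\A^\ell$. This base is thus a retract of an affine space, so the second bundle is trivial as well. Consequently $X=J\times\A^{2\ell^2}$ is a form of $\A^{4\ell^2+2\ell}$ split by $L$. It is stably birational to $B$ and has $K$-points above $(P,0,0)$.
\end{proof}

\subsection{Choice of the lines}\label{data}
Fix a central division algebra $A$ of prime degree $\ell$ over $k$, an element $\theta\in A\smallsetminus k$, an integer $\mu\in\{0,1\}$ and $\kappa,\sigma\in k^\times$. With a parameter $\tau$, put
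\[
q(b)=b\,N(b-\tau^\mu\theta),\qquad p(b)=q(b)|_{\tau=0}+\kappa .
\]
We make two assumptions.
\begin{enumerate}[\rm(H1),leftmargin=*]
\item The elements $2$ and $\sigma$ are reduced norms, and $p$ is separable.
\item For all roots $b_1,b_2\in\bar k$ of $p$, equal or not, $b_1+2b_2\neq0$. Every extension of $k$ containing $b_1$, $b_2$ and an $\ell$-th root of $(b_1+2b_2)/\sigma$ splits $A$.
\end{enumerate}
Over $k(\tau)$, the equations
\[
F_0=a+e-1=0,\qquad F_3=\tau^{2\ell}(b+2c)-\sigma ea^\ell=0
\]
define an affine plane, on which both $(e,b)$ and $(e,c)$ are coordinate systems. So $f_1=q(b)+\kappa e$ and $f_2=q(c)+\kappa e$ are coordinates. From now on $B$ denotes the corresponding variety, given by the further equations
\[
F_1=N(z)-f_1=0,\qquad F_2=N(w)-f_2=0 .
\]

\begin{example}\label{exR}
Take $k=\R$, Hamilton's quaternions, $\theta=-3+\sqrt2\,i$, $\mu=0$, $\kappa=6$ and $\sigma=1$. Then $p=(b+1)(b+2)(b+3)$, and (H2) holds because $b_1+2b_2<0$. This is the variety of the introduction. The same data make sense over the real algebraic numbers.
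\end{example}

\begin{example}\label{exC}
Let $A$ be the symbol algebra $(s,g)$ of degree $\ell$, over an extension $k$ of $\C(s,g)$ which does not split it. Take $\theta$ with $\theta^\ell=s$, and $\mu=1$, $\kappa=-1$, $\sigma=s$. Then $p=b^{\ell+1}-1$. We have $b_1+2b_2\in\C^\times$, so the fields in (H2) contain $s^{1/\ell}$.
\end{example}

\begin{lemma}\label{lines}
Let $K\supset k(\tau)$ carry a henselian valuation $v$ which is trivial on $k$ and has $v(\tau)>0$. Then $B_K$ satisfies the hypotheses of Proposition~\ref{criterion}.
\end{lemma}
\begin{proof}
Let $P$ be the point $b=c=e=0$, $a=1$. There we have
\[
df_1=q'(0)\,db+\kappa\,de,\quad df_2=q'(0)\,dc+\kappa\,de,\quad \sigma\,de=\tau^{2\ell}(db+2\,dc).
\]
Since $v(q'(0))=\ell\mu v(\tau)<2\ell v(\tau)$, the intersection at $P$ is transversal.

Let $x=(a,e,b,c)$ be another common point, and extend $v$ to $K(x)$. By Hensel's lemma it suffices to show that the residue field of $v$ on $K(x)$ splits $A$. If $v(e)<0$, then $v(a)=v(e)$ and $v(b)=v(c)=v(e)/(\ell+1)$, which contradicts $F_3=0$. So $a,e,b,c$ are integral, and $F_3=0$ gives $v(a)>0$ or $v(e)>0$.

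If $v(a)>0$, then $b$ and $c$ reduce to roots $b_1,b_2$ of $p$, and $a/\tau^2$ reduces to an $\ell$-th root of $(b_1+2b_2)/\sigma$. We conclude by (H2).

If $v(e)>0$, then $(b,c)\neq(0,0)$ as $x\neq P$. Say $v(b)\leq v(c)$; the other case is the same. Then $F_3=0$ gives $v(e)\geq2\ell v(\tau)+v(b)$, and $f_1=0$ gives $v(N(b-\tau^\mu\theta))\geq2\ell v(\tau)$. Hence $b/\tau^\mu$ reduces to a root of the minimal polynomial of $\theta$, and $k(\theta)$ splits $A$.
\end{proof}

\subsection{An auxiliary variety}
Let $E$ be the $k$-variety $\{N(z)=p(b)\neq0\}$. It is smooth and geometrically rational. In both examples it has $k$-points with scalar $z$. The next proof uses unramified cohomology as in~\cite{CO}.

\begin{lemma}\label{Eirr}
The variety $E\times G$ is not retract rational in Example~\ref{exR}, nor in Example~\ref{exC} when $\C(s,g)\subset k\subset\C(\!(s)\!)(\!(g)\!)$.
\end{lemma}
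\begin{proof}
Let $b_1$ be the root $-1$, respectively $1$, of $p$. Consider $\chi=[A]\cup(b-b_1)\in H^3(E\times G,\mu_\ell^{\otimes2})$. Its residue at a discrete valuation $v$ of the function field, trivial on $k$, is $v(b-b_1)[A]$. If $v(b-b_1)$ is prime to $\ell$, then so is $v(N(z))=v(p(b))$, since $p$ is separable of degree $\ell+1$. In that case $A$ splits over the residue field. Thus $\chi$ is unramified.

If $E\times G$ were retract rational, $\chi$ would agree with a class from $k$ at the generic point, and hence at all points by specialisation. In Example~\ref{exR}, however, $\chi$ vanishes at real points with $b=0$ and does not vanish at real points with $b=-5/2$.

In Example~\ref{exC}, scalar values of $z$ embed $C_k$ in $E\times\{1\}$, where $C$ is the complex curve $z^\ell=p(b)\neq0$. The class $\chi$ vanishes at the complex points of $C$. Its value at the generic point of $C_k$ is $(s)\cup(g)\cup(b-1)$. Taking residues in $\C(C)(\!(s)\!)(\!(g)\!)$ leaves the class of $b-1$ in $\C(C)^\times$ modulo $\ell$-th powers, which is nontrivial by Kummer theory.
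\end{proof}

\section{Specialisation of the forms}\label{special}

We keep the data of Section~\ref{data}. Call an irreducible $k$-variety \emph{split} if its function field splits $A$.

\begin{proposition}\label{volume}
For every $n\geq1$, the variety $B$ over $k(\!(\tau^{1/n})\!)$ satisfies
\[
\rho(B)=[V]-2[E\times G]+2[G]-[T]+j+S .
\]
Here $V$ and $T$ are geometrically irreducible, $j\in\Z$, and $S$ is an integral combination of split varieties.
\end{proposition}

Put $\varpi=\tau^{1/n}$. We work in $\mathcal T=A^\times\times A^\times\times\mathbb G_m^5$, with coordinates $(z,w,a,e,b,c,\varpi)$. Scaling each of them makes $\mathcal T$ a $\mathbb G_m^7$-torsor over $\mathcal P=(\PP(A)\smallsetminus\{N=0\})^2$. Locally on $\mathcal P$, the terms $N(z)$ and $N(w)$ are units times monomials.

A \emph{weight} $\omega$ assigns real numbers $\omega_z,\omega_w,\omega_a,\omega_e,\omega_b,\omega_c$ to the first six coordinates, and the number $1$ to $\tau$. The term $N(z)$ has weight $\ell\omega_z$. Let $\ini F$ be the sum of the terms of $F$ of least weight, and put
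\[
B_\omega=\{\ini F_0=\dots=\ini F_3=0\}\subset\mathcal T .
\]
The weights with given initial forms $\ini F_0,\dots,\ini F_3$ make up a relatively open polyhedron, which we call a \emph{cell}. No cell contains a line.

We record two facts, which hold equally for $c$ and $f_2$. First,
\begin{equation}\label{inq}
\ini q(b)=b\,N(\nu_b),\qquad \nu_b=b,\quad b-\tau^\mu\theta,\quad\text{or}\quad-\tau^\mu\theta,
\end{equation}
according as $\omega_b<\mu$, $\omega_b=\mu$ or $\omega_b>\mu$. Its nonzero roots are simple. Second,
\begin{equation}\label{noe}
\text{if $\omega_a\leq0$ and $b$ occurs in $\ini F_3$, then $\ini f_1=\ini q(b)$.}
\end{equation}
Indeed, $q(b)$ then has weight at most $\omega_b+\ell\mu<\omega_b+2\ell\leq\omega_e+\ell\omega_a\leq\omega_e$.

\begin{lemma}\label{nondeg}
For every $\omega$, the four initial equations have independent differentials along $B_\omega$.
\end{lemma}
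\begin{proof}
The variable $z$ occurs only in $F_1$, and $dN\neq0$ on $A^\times$. Likewise $w$ occurs only in $F_2$. So it suffices to fix $\varpi$ and to show that $\ini F_0$, $\ini F_3$ and any subset of $\{\ini f_1,\ini f_2\}$ form a transversal system in the torus of $(a,e,b,c)$. We may assume that none of the equations in this system is a monomial.

Suppose $\omega_a>0$. Then $\ini F_0=0$ means $e=1$. On this locus $\ini f_1$ is $b^{\ell+1}$, $p(b)$ or $\kappa$, according as $\omega_b$ is negative, zero or positive, and similarly for $f_2$. If $a$ occurs in $\ini F_3$, the derivative in $a$ is nonzero, and we are done because $p$ is separable. Otherwise $\ini F_3=0$ means $b+2c=0$. By (H2), $p(b)$ and $p(c)$ then have simple zeros and no common zero.

Suppose $\omega_a\leq0$. Then $\ini F_0=0$ means $a=1-e$, $a=1$ or $a=-e$. One of $b,c$ occurs in $\ini F_3$, say $c$; the other case is the same. Solving for $c$ leaves free coordinates $(e,b)$. The equation $\ini f_1=0$ is smooth, being linear in $e$ or separable in $b$. By~\eqref{noe}, $\ini f_2=\ini q(c)$, which is a monomial unless $\omega_c=\mu$. So assume $\omega_c=\mu$. Then $\omega_e\geq2\ell+\mu$ and $a=1$.

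If $b$ does not occur in $\ini F_3$, then $c$ is a constant multiple of $e$, and $q(c)=0$ fixes $e$ transversally. Moreover $\ini f_1$ has simple zeros in $b$. Indeed, if $e$ occurs in it, then $q(b)$ has weight at least $2\ell+\mu$, so $\omega_b>\mu$ and $\ini f_1$ has degree at most one in $b$.

If $b$ occurs in $\ini F_3$, then $\ini f_1=q(b)$, and $\ini F_3=0$ either determines $e$ or means $b+2c=0$. In the latter case $q(b)$ and $q(c)$ have no common zero in the torus, since the irreducible polynomials $N(c-\theta)$ and $N(-2c-\theta)$ are not proportional.
\end{proof}

\begin{lemma}\label{cells}
Modulo classes of split varieties, $\rho(B)=\sum_\gamma(-1)^{\dim\gamma}[B_\gamma]$. Here $\gamma$ runs over the bounded cells and $B_\gamma=B_\omega$ for $\omega\in\gamma$.
\end{lemma}
\begin{proof}
The closed cones over the cells, with their faces, form a rational fan. Its support is the half-space of $\R^7$ on which $\varpi$ has nonnegative weight. Choose a smooth refinement $\Sigma$. Let $\mathcal B$ be the closure of $\{F_0=\dots=F_3=0\}\subset\mathcal T$ in the associated bundle of toric varieties over $\mathcal P$. It is proper over $\mathcal P\times\A^1_\varpi$.

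In a toric chart, $F_i$ is a monomial times a regular function whose restriction to the closed orbit is given by the corresponding initial form. By Lemma~\ref{nondeg}, $\mathcal B$ is therefore smooth and transversal to all toric strata along $\varpi=0$. So its special fibre has simple normal crossings. Slice $\Sigma$ at weight $1$ for $\tau$. The strata of the special fibre are indexed by the bounded faces $\delta$ of the slice, and those indexed by $\delta$ contribute $(-1)^{\dim\delta}[B_\omega]$ for $\omega$ interior to $\delta$. Indeed, $B_\omega$ is a torsor under a split torus over a dense open subset of their union.

In the closure of a cell $\gamma$ the bounded faces form a deformation retract, so their alternating count is $1$. By inclusion and exclusion, the alternating count of those interior to $\gamma$ is $\sum_{\gamma'}(-1)^{\dim\gamma-\dim\gamma'}$, summed over the nonempty faces $\gamma'$ of $\bar\gamma$. This is $(-1)^{\dim\gamma}$ if $\gamma$ is bounded and $0$ otherwise. Thus the strata of $\mathcal B$ contribute exactly the sum in the statement.

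By resolution of singularities, embed a neighbourhood of the special fibre of $\mathcal B$ in a smooth variety, proper over $\A^1_\varpi$, whose special fibre has simple normal crossings. It remains to see that a stratum $\Delta$ which is not split meets $\mathcal B$. Blowing up $\Delta$ gives a valuation whose residue field is purely transcendental over $k(\Delta)$. The form $N$ is anisotropic over this field, so the valuation has a centre on $\mathcal P\times\{0\}$. By properness it has a centre in the special fibre of $\mathcal B$, and this centre is the generic point of $\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{volume}]
Let $\omega$ lie in a bounded cell with $B_\omega\neq\emptyset$. Then $N(z)$ occurs in $\ini F_1$, since otherwise $\omega_z$ could be increased indefinitely. Hence $\ini F_1=N(z)-\ini f_1$, and likewise for $F_2$. In particular $\omega_z$ and $\omega_w$ are determined by the other weights. In every case retained below, $\ini F_0=\ini F_3=0$ is geometrically irreducible, and hence so is $B_\omega$.

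Suppose that $\ini f_2=\ini q(c)$. By~\eqref{inq} and (H1), we can write $w=a\tau^{-2}\nu_c\,w_0w'$ with a constant $w_0\in A^\times$ so that $\ini F_2=0$ becomes the first of the equations
\begin{equation}\label{subst}
N(w')=\frac{2\tau^{2\ell}c}{\sigma a^\ell},\qquad N(z')=\frac{\tau^{2\ell}b}{\sigma a^\ell}.
\end{equation}
If $\ini f_1=\ini q(b)$, we obtain the second in the same way.

\emph{Case $\omega_a\leq0$.} We show that $B_\omega$ is rational. The term $\sigma ea^\ell$ occurs in $\ini F_3$. Otherwise $\omega_b=\omega_c$, and the cell is unbounded: one can decrease both if $\omega_b<\mu$, and increase $\omega_e$ if $\omega_b\geq\mu$. Also, $\ini F_0=0$ expresses $a$ in terms of $e$.

If both $b$ and $c$ occur in $\ini F_3$, then~\eqref{noe} and~\eqref{subst} give $e=N(z')+N(w')$. So $B_\omega$ is birational to the space of $(z',w',\varpi)$.

If only one occurs, say $c$, we get $e=N(w')$. The variable $b$ occurs in $\ini f_1$, since otherwise $\omega_b$ could be increased indefinitely. The remaining equation is thus $N(z)=bN(\nu_b)$ or $N(z)=bN(\nu_b)+\kappa N(w')$. After dividing $z$ and $w'$ by $\nu_b$, it can be solved for $b$.

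\emph{Case $\omega_a>0$.} Here $e=1$. The term $\sigma ea^\ell$ occurs in $\ini F_3$, since otherwise $\omega_a$ could be increased indefinitely. Next, $\omega_c>0$ is impossible. If $c$ did not occur in $\ini F_3$ we could increase $\omega_c$, and if it did we could move $(\omega_a,\omega_b,\omega_c)$ in the direction $(1,\ell,\ell)$. The same applies to $\omega_b$. We are left with
\[
-2\ell<\omega_b,\omega_c\leq0,\qquad \ell\omega_a=2\ell+\min(\omega_b,\omega_c).
\]
This region consists of six bounded cells. Using~\eqref{subst}, we read off their classes:
\[
\begin{array}{l|c|l}
\text{cells}&\text{dimension}&\text{stable birational class}\\ \hline
\omega_b=\omega_c=0&0&V:=B_\omega\\
\omega_c<\omega_b=0\ \text{ and }\ \omega_b<\omega_c=0&1&E\times G\\
\omega_b=\omega_c<0&1&T:=\{N(z')+N(w')=1\}\\
\omega_c<\omega_b<0\ \text{ and }\ \omega_b<\omega_c<0&2&G
\end{array}
\]
For instance, if $\omega_c<\omega_b=0$, the equations are $N(z)=p(b)$ and $N(w')=1$, with $a$ and $\varpi$ free. Lemma~\ref{cells} now gives the formula.
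\end{proof}

\section{Irrational forms over real closed fields}\label{real}

\begin{proposition}\label{realprop}
Let $R$ be a real closed field and $\tau\in R$ a positive infinitesimal. The variety $B_R$ of Example~\ref{exR} is not stably rational. It is stably birational to a form of $\A^{20}$ split by $R(\sqrt{-1})$.
\end{proposition}
\begin{proof}
The convex hull of $\Q$ in $R$ is a henselian valuation ring containing the real algebraic numbers. The second assertion thus follows from Lemma~\ref{lines} and Proposition~\ref{criterion} with $\ell=2$.

The variety $B$ is defined over the ordered field $\Q(\tau)$. For fixed $r$ and $d$, the existence of mutually inverse rational maps of degree at most $d$ between $B\times\A^r$ and an affine space is a first-order condition. By Tarski's principle, if $B_R$ is stably rational, then so is $B$ over the real Puiseux series in $\tau$, and hence over some $\R(\!(\tau^{1/n})\!)$. Then $\rho(B)=1$ by Theorem~\ref{spec}.

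By Lemma~\ref{Eirr}, the class $[E\times G]$ differs from $1$ and from $[G]$. It is not split, as $E\times G$ has a smooth real point. By Proposition~\ref{volume}, its coefficient in $\rho(B)$ is at most $-1$, a contradiction.
\end{proof}

This proves Theorem~\ref{main}~(i).

\section{Irrational cyclic quotients}\label{cyclic}

Fix a prime $\ell$. We use Example~\ref{exC} over $k=\C(s,g,y)=\C(\PP^3)$, where $y$ is an extra variable, and we put $L=k(s^{1/\ell})$. We first descend our form to a rational function field.

\begin{lemma}\label{descent}
There is a form $Y$ of an affine space over $k(\lambda)$, split by $L(\lambda)$ and with a rational point, such that $\rho(Y)$ over each $k(\!(\lambda^{1/n})\!)$ is given by the formula of Proposition~\ref{volume}.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lines} to the henselisation of $k(\tau)$ at $\tau=0$. The hypotheses of Proposition~\ref{criterion} then already hold over a finite extension $K\subset k(\!(\tau)\!)$ of $k(\tau)$. Let $X$ be the resulting form over $K$, split by $KL$.

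The field $K$ is the function field of a curve over $k$, with a $k$-point $P_0$ at which the completion is $k(\!(\tau)\!)$. Choose a closed point $P_1$ whose residue field contains $L$. By Riemann--Roch, there is $\lambda\in K$ with divisor of zeros $P_0+rP_1$ for some large $r$. Scale it so that $\lambda/\tau$ takes the value $1$ at $P_0$. Then $k(\!(\lambda^{1/n})\!)=k(\!(\tau^{1/n})\!)$ for all $n$.

Let $Y$ be the Weil restriction of $X$ from $K$ to $k(\lambda)$. It is a form of affine space split by $L(\lambda)$, with a rational point. The completion of $K$ at $P_1$ contains $L$ and so splits $X$. Hence $Y_{k(\!(\lambda)\!)}$ is the product of $X_{k(\!(\tau)\!)}$ with an affine space.
\end{proof}

A variety which is irrational over $k$ can have a rational total space over $\C$. We avoid this by arranging for the strata of $\rho(Y)$ to lie over a surface of general type, which their total spaces remember.

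\begin{proposition}\label{total}
There is a form $Y'$ of an affine space over $k$, split by $L$ and with a rational point, such that the field $k(Y')$ is not stably rational over $\C$.
\end{proposition}
\begin{proof}
The field $\Omega=\bigcup_n\C(\!(t^{1/n})\!)$ is abstractly isomorphic to $\C$, so it suffices to construct $Y'$ with $\Omega$ in place of $\C$.

\emph{Step 1: a degeneration.} Choose a smooth projective complex variety $\mathcal Y$ and a morphism $(\pi,\lambda)\colon\mathcal Y\to\PP^3\times\PP^1$ with generic fibre birational to $Y$. By semistable reduction~\cite{KKMS}, after replacing $\lambda$ by a root we may assume that $\lambda^{-1}(0)$ is reduced with simple normal crossings. Let $\Delta$ run over its strata, and let $\Delta_k$ be the generic fibre of $\Delta\to\PP^3$, possibly empty. Then
\begin{equation}\label{overk}
\sum_\Delta(-1)^{c(\Delta)}[\Delta_k]=[V]-2[E\times G]+2[G]-[T]+j+S .
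\end{equation}

Let $\mathcal C$ be the blow-up of $\{\eta\eta'=t^2\}\subset\PP^1\times\PP^1\times\A^1$ at its singular point. Its fibre over $t=0$ is a reduced chain $C_1\cup C_0\cup C_2$ of rational curves, where $C_0$ is exceptional. The morphism $\lambda=\eta+\eta'\colon\mathcal C\to\PP^1$ maps $C_1$ and $C_2$ isomorphically. Its divisor of zeros is the sum of $C_0$ and the two sections $\eta=\pm it$.

Consider $\mathcal Y\times_{\PP^1}\mathcal C$ near $t=0$. Away from these two sections it is smooth, with a reduced special fibre having simple normal crossings. At the sections it has a local equation $tx=z_1\cdots z_r$. Blowing up the components of the special fibre lying over $C_0$, one after another, gives a small resolution with the $r$ charts
\[
t=z_1\cdots z_{i-1}t',\qquad z_i=t'z',\qquad x=z'z_{i+1}\cdots z_r .
\]
The special fibre is now reduced with simple normal crossings, and no stratum lies in $x=0$. Up to birational equivalence, its strata are two copies of $\mathcal Y$ and, for each $\Delta$, one copy of $\Delta\times C_0$ of codimension $c(\Delta)$ and two copies of $\Delta$ of codimension $c(\Delta)+1$.

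Let $H,H'$ be general forms of large degree $d$ on $\PP^3$, and let $\mathcal X$ be the hypersurface $H=\eta H'$ in this resolution. It is a general member of a base point free system, hence transversal to all strata. Put $D=\{H=0\}\subset\PP^3$ and $\Delta_D=\Delta\cap\pi^{-1}(D)$. As $\eta=0$ on $C_0$, the fibre of $\mathcal X$ over $\C(\!(t)\!)$ has specialisation
\begin{equation}\label{overC}
[X_1]+[X_2]-\sum_\Delta(-1)^{c(\Delta)}[\Delta_D]\in\Z[\SB_\C],
\end{equation}
where $X_1$ and $X_2$ are the parts lying over $C_1$ and $C_2$.

The variety $\mathcal X_\Omega$ is smooth. It is connected, being the preimage of an ample divisor under a surjection from an irreducible projective variety onto $\PP^3\times\PP^1$. Its generic fibre over $\PP^3_\Omega$ is birational to the base change $Y'$ of $Y$ along
\[
k(\lambda)\hookrightarrow\Omega(s,g,y),\qquad \lambda\mapsto H/H'+t^2H'/H .
\]
By Theorem~\ref{spec}, it remains to show that~\eqref{overC} is not $1$.

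\emph{Step 2: the strata which dominate $\PP^3$.} Put $k'=\C(D)$. The surface $D$ meets the line $s=g=0$ transversally, so $\C(s,g)\subset k'\subset\C(\!(s)\!)(\!(g)\!)$. Thus $A$ stays a division algebra over $k'$, and Lemma~\ref{Eirr} applies. Let $W$ be a complex variety with function field $k'(E\times G)$. It dominates $D$, so $[W]\neq1$. We show that $[W]$ has a positive coefficient in~\eqref{overC}.

Identity~\eqref{overk} amounts to finitely many stable birational equivalences. These spread out over a dense open subset of $\PP^3$, as do the splittings of $A$ on the terms of $S$. As $D$ is general, \eqref{overk} remains true for the fibres at the generic point of $D$. Also, if $\Delta$ dominates $\PP^3$, every component of $\Delta_D$ dominates $D$. So these strata contribute to~\eqref{overC} the total spaces over $D$ of
\begin{equation}\label{overD}
2[E\times G]+[T]-[V]-2[G]-j-S',
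\end{equation}
where $S'$ is a combination of split $k'$-varieties.

Suppose that the total space of an irreducible $k'$-variety $M$ is stably birational to $W$ over $\C$. The resulting rational map $W\times\A^r\dashrightarrow D$ factors through the projection to $D$, because $E\times G$ is geometrically rational and $D$ is not uniruled. The induced dominant self-map of $D$ is birational, since $D$ is of general type. Hence $M$ is stably birational over $k'$ to the conjugate of $E\times G$ by an automorphism of $k'$. This conjugate has a smooth rational point and is not retract rational. So $M$ is neither split nor retract rational. The last three terms of~\eqref{overD} therefore do not involve $[W]$, and the coefficient of $[W]$ coming from~\eqref{overD} is at least $1$.

\emph{Step 3: the other strata.} The fibres of the maps $\Delta\to\PP^3$ form a bounded family. So there is $g_0$, independent of $D$, such that two general points of a component of such a fibre lie on an irreducible curve in it of geometric genus at most $g_0$.

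Suppose that $\pi(\Delta)\neq\PP^3$ and that a component $\Delta'$ of $\Delta_D$ is stably birational to $W$. As $D$ is not uniruled, there is a dominant map $\Delta'\dashrightarrow D$. Since $\dim\pi(\Delta')\leq1$, this map is not constant on the components of the general fibre of $\pi|_{\Delta'}$. Thus $D$ is covered by a family of curves $C$ of geometric genus at most $g_0$. For the general member of a covering family,
\[
2g_0-2\geq K_D\cdot C\geq d-4,
\]
which is false for large $d$. So these strata do not involve $[W]$.

The terms $[X_1]$ and $[X_2]$ can only increase the coefficient of $[W]$. It is therefore positive, and~\eqref{overC} is not $1$.
\end{proof}

A rescaling turns the Galois action on $Y'$ into a polynomial automorphism.

\begin{proposition}\label{auto}
Let $m$ be a multiple of $\ell$. There is an automorphism $\varphi$ of order $m$ of a polynomial ring $\C[x_0,g,y,x_1,\dots,x_r]$ which multiplies $x_0$ by a primitive $m$-th root of unity and has $k(Y')$ as its field of invariants.
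\end{proposition}
\begin{proof}
Put $x_0=s^{1/m}$. The field $k(x_0)=\C(x_0,g,y)$ contains $L$, so
\[
\mathcal O(Y')\otimes_kk(x_0)=k(x_0)[X_1,\dots,X_r].
\]
A generator $\varphi$ of the Galois group of $k(x_0)/k$ acts on this ring, and its field of invariants in the fraction field is $k(Y')$. After an affine change of variables, the $X_i$ vanish at a $k$-point of $Y'$ and their differentials at that point are defined over $k$. Then
\[
\varphi(X_i)=X_i+\sum_{|\nu|\geq2}c_{i\nu}X^\nu,\qquad c_{i\nu}\in\C(x_0,g,y).
\]
Choose a nonzero $\delta\in\C[s,g,y]$ such that all $\delta c_{i\nu}$ lie in $\C[x_0,g,y]$, and put $x_i=X_i/\delta$. As $\varphi$ fixes $\delta$,
\[
\varphi(x_i)=x_i+\sum_{|\nu|\geq2}\delta^{|\nu|-1}c_{i\nu}x^\nu .
\]
So $\varphi$ maps $\C[x_0,g,y,x_1,\dots,x_r]$ into itself. Since $\varphi^m$ is the identity, it is an automorphism of this ring, and its action on $x_0$ shows that its order is $m$.
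\end{proof}

Taking for $\ell$ a prime factor of $m$, Propositions~\ref{total} and~\ref{auto} prove Theorem~\ref{main}~(iii). For $m=\ell$, Galois descent shows that $\C(x_0)[g,y,x_1,\dots,x_r]^\varphi$ is the coordinate ring of a form of $\A^{r+2}$ over $\C(s)$, split by $\C(s^{1/\ell})$. Its function field is $k(Y')$, which proves (ii).

\end{document}
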